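\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbf{n}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}

\title[Inverse mean curvature flow]{Inverse mean curvature flow; smoothness at almost every time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak inverse mean curvature flow of Huisken and Ilmanen is the family of level sets of a Lipschitz solution of a degenerate elliptic equation. The flow can jump, and its level sets need not be $C^2$. We show that, in every manifold of dimension at most ten, a proper weak flow is a smooth classical flow outside a closed set of times of measure zero. Up to dimension nine, this set has zero $\frac12$-dimensional Hausdorff measure. In all dimensions we identify the singular times. At each of them the flow jumps, or the level set has a singular point, or its minimal part fails to be strictly stable. At the singular points, the solution vanishes to higher than second order.
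\end{abstract}
\maketitle

\section{Introduction}

In inverse mean curvature flow, a hypersurface moves outward with speed $1/H$. Geroch, \cite{G}, found that the Hawking mass is monotone along it. The classical flow breaks down when $H$ reaches zero. Huisken and Ilmanen, \cite{HI1}, continued it for all time by writing the hypersurfaces as the level sets of a function $u$, which then solves
\begin{align}	\label{e:imcf}
	\dv\,\frac{\nabla u}{|\nabla u|}=|\nabla u|\, .
\end{align}
A locally Lipschitz function $u$ is a weak solution if it minimizes $w\mapsto\int|\nabla w|+w\,|\nabla u|$ among its compactly supported perturbations. Huisken and Ilmanen proved existence and uniqueness, and used the weak flow to prove the Riemannian Penrose inequality. It has since become a basic tool in the study of scalar curvature; see, e.g., \cite{BN}.

Much less is known about its regularity. The level sets are $C^{1,\alpha}$ away from a singular set of codimension seven, and on almost every level $H$ is positive almost everywhere, \cite{HI1}. Heidusch, \cite{He}, proved local $C^{1,1}$ estimates, and no more can be expected just after a jump. Smoothness is known in special situations. It holds for a short time if the initial hypersurface is strictly mean convex and strictly outward minimizing, \cite{HI1}. In Euclidean space it holds for all time if the initial hypersurface is strictly mean convex and star-shaped, \cite{Ge,U}. In \cite{HI2}, Huisken and Ilmanen bounded $H$ from below on star-shaped flows, and concluded that weak flows in Euclidean space are smooth outside a compact set; see \cite{LW,SZ} for other ambient spaces. This leaves the question of whether a general weak flow is classical at most times, or even on any time interval following a jump. As far as we know, for the times before the flow becomes star-shaped this was open even in $\RR^3$.

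We answer the question in dimensions up to ten. Our standing assumption is that of the existence theory in \cite{HI1}:
\begin{enumerate}
\item[($\star$)] $M^{n+1}$ is a smooth complete connected Riemannian manifold, and $E_0\subset M$ is a nonempty bounded open set with smooth boundary. The locally Lipschitz function $u$ is a weak solution of \eqref{e:imcf} on $M\setminus\overline{E_0}$, with $\{u<0\}=E_0$, and the sets $E_t=\{u<t\}$ are bounded.
\end{enumerate}
Let $\Sigma_t=\partial E_t$. A time $t>0$ is {\it regular} if $u$ is smooth, with $\nabla u\neq0$, on a neighborhood of $\{u=t\}$. The regular times form an open set, and on it $\Sigma_t$ is a classical flow of smooth closed hypersurfaces with $H>0$. The other positive times are {\it singular}. They form a closed subset $\cS$ of $(0,\infty)$.

\begin{Thm}	\label{t:main}
Assume ($\star$). If $\dim M\leq9$, then $\cH^{1/2}(\cS)=0$. If $\dim M=10$, then $\cS$ has Hausdorff dimension less than one.
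\end{Thm}

There is no assumption on the curvature of $M$ or on the shape of $E_0$. The statement has the same form as the structure theorem for the Navier--Stokes equations that goes back to Leray, \cite{Le}.

{\it The degeneracy.} The spacing between the levels is $v=|\nabla u|^{-1}$. Along a smooth flow $v=1/H$, and
\begin{align}	\label{e:jacobi}
	H^2\,\partial_tv=L\,v\, ,\qquad L=\Delta^T+P\, ,\qquad P=|A|^2+\Ric(\nn,\nn)\, .
\end{align}
Here $L$ is the stability operator of the level set. The Lipschitz bound for $u$ is a lower bound for $v$, and smoothness amounts to an upper bound. Where $v$ is large, the time derivative drops out of \eqref{e:jacobi} and $v$ is close to a Jacobi field. So $v$ should only be able to blow up on a part of the level set where $H=0$, and only if this part fails to be strictly stable.

The next theorem confirms this. We call $t$ a {\it jump time} if $\{u=t\}$ has positive volume; there are at most countably many. A point of $\Sigma_t$ is a {\it singular point} if $\Sigma_t$ is not a $C^1$ hypersurface near it. There are none if $\dim M\leq7$. If $\Sigma_t$ has no singular points, then it has bounded mean curvature and is of class $W^{2,q}$ for all $q<\infty$. So the index form
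\[
	Q(\psi)=\int_{\Sigma_t}|\nabla^T\psi|^2-P\,\psi^2
\]
is defined on $W^{1,2}(\Sigma_t)$. We say that {\it the minimal part of $\Sigma_t$ is strictly stable} if $Q(\psi)>0$ for every nonzero $\psi\in W^{1,2}(\Sigma_t)$ with $H\psi=0$ almost everywhere. This holds vacuously if $H>0$ almost everywhere.

\begin{Thm}	\label{t:three}
Assume ($\star$), in any dimension. A time $t>0$ is singular if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $t$ is a jump time.
\item[(b)] $\Sigma_t$ has a singular point.
\item[(c)] Neither (a) nor (b) holds, and the minimal part of $\Sigma_t$ is not strictly stable.
\end{enumerate}
In case (c), $\ r^{-1/2}\,\Vol\{t\leq u\leq t+r\}\to\infty$ as $r\downarrow0$. The set of times where (c) holds has $\cH^{1/2}$ measure zero.
\end{Thm}

This already gives Theorem~\ref{t:main} up to dimension seven. To count the times in (b), we show that $v$ grows faster than the curvature near a singular point. Let $\Sing$ be the union over $t>0$ of the singular sets of the $\Sigma_t$.

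\begin{Thm}	\label{t:decay}
Assume ($\star$) and $n\geq7$. There is $\gamma=\gamma(n)>1$ with the following property. For each compact $K\subset\{u>0\}$ there are $C$ and $r_0>0$ so that, for all $x_0\in\Sing\cap K$,
\[
	|\nabla u|\leq C\,\dist(\cdot,x_0)^{\gamma}\qquad\text{almost everywhere on }B_{r_0}(x_0)\, .
\]
The set $u(\Sing)$ has Hausdorff dimension at most $(n-7)/(1+\gamma)$. For almost every $t$, the singular set of $\Sigma_t$ has dimension at most $n-8-\gamma$, and it is empty if this number is negative.
\end{Thm}

In particular, $u$ is twice differentiable at each singular point, with zero Hessian. In terms of the function $u$, Theorem~\ref{t:main} gives:

\begin{Cor}	\label{c:dense}
Assume ($\star$) and $\dim M\leq10$. Then $u$ is smooth on an open dense subset of $\{u>0\}$ that contains almost every point of $\{u>0\}$ where $\nabla u\neq0$.
\end{Cor}

The set $\cS$ can be uncountable, even without jumps. On $\RR^{n+1}$, take a smooth metric $dr^2+\omega(r)^2g_{S^n}$, where $\omega$ increases to infinity and $\omega'$ vanishes exactly on a Cantor set in $(1,2)$. Then $u=n\log(\omega(r)/\omega(1))$ is a weak solution on $\{r>1\}$, since $\dv\,\partial_r=\langle\partial_r,\nabla u\rangle=|\nabla u|$. Its singular times form a Cantor set, and all of them are of type (c). We do not know whether the exponent $\frac12$ is sharp. We also do not prove smoothness at almost every time in dimensions above ten.

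{\it The method.} The idea for the singular points comes from the work of Colding and Minicozzi, \cite{CM}, on the level set equation for mean curvature flow. They reduce the regularity of $u$ to upper and lower bounds for the Jacobi field $v=|\nabla u|^{-1}$, and they read these bounds off from the bottom of the spectrum of a stability operator. At their non-generic singularities $v$ grows faster than $|A|$, and the Hessian vanishes. We also bound $v$ from above and below for \eqref{e:imcf}. There are two new difficulties: \eqref{e:jacobi} is nonlinear, and the flow is not known to be smooth before the time in question. So we work on the smooth approximating flows of \cite{HI1}, and we need estimates that use no information about $v$ at an earlier time.

The upper bound for $v$ is in Section~\ref{s:stable}. The set $\{H=0\}$ is only measurable, so we use the index form in place of a barrier. The mean curvatures of the approximating flows converge only weakly. This is enough, since $H$ has a sign and $|A|^2-H^2$ is weakly continuous. If the minimal part is strictly stable, then $-L+C\,H^2$ is uniformly positive on all nearby approximating hypersurfaces. On a power of $v=1/H$, the added term is of lower order. This gives a differential inequality with superlinear absorption for an integral of $v$. The closest earlier argument is in \cite{HI2}, where the absorption in the integral estimates comes from star-shapedness. For the model equation $v_t=v^2(\Delta v+v)$ on a fixed domain, the role of the first eigenvalue was found by Friedman and McLeod, \cite{FM}.

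In Section~\ref{s:unstable} the minimal part is not strictly stable. We localize Geroch's computation with a test function $\psi$ that has $H\psi=0$ and $Q(\psi)\leq0$. This shows that $H$ recovers slowly, so the flow sweeps out a lot of volume in a short time.

Section~\ref{s:points} treats the singular points. After rescaling, the levels converge to area-minimizing hypersurfaces, and $v$ gives a positive supersolution of the Jacobi equation on the limit. Comparing it with $|A|$ by Simons' inequality gives the exponent $\gamma>1$. The growth of positive Jacobi fields on minimizing cones is known from \cite{Si2,Wa}. Its use in counting singular levels is due to Chodosh, Mantoulidis and Schulze, \cite{CMS1,CMS2}, for families of minimizers, and we follow their counting argument.

\section{Preliminaries}	\label{s:prelim}

In this section we recall the facts that we need about the level sets and their smooth approximations. On a hypersurface, $\nn$ is the outward unit normal, $H=\dv\,\nn$, and $\nabla^T$ and $\Delta^T$ are the tangential gradient and the Laplacian. Along a smooth flow, $\partial_t$ is the derivative along the normal trajectories. Integrals are over the time slice unless we say otherwise.

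\subsection{The level sets}

A set $E$ is a {\it $\Lambda$-minimizer} in an open set $W$ if
\[
	\Per(E;W')\leq\Per(F;W')+\Lambda\,\Vol(E\triangle F)\qquad\text{whenever }E\triangle F\Subset W'\Subset W\, .
\]
It is a {\it minimizer} if $\Lambda=0$. By its boundary we mean the support of its perimeter measure. We use the following standard facts, where the ambient dimension is $m+1$; see \cite{Ta}, \cite[Part III]{Ma} and \cite[Theorem 1.3]{HI1}. In (M1) and (M2) the ambient metrics may vary, provided they converge smoothly.
\begin{enumerate}
\item[(M1)] A sequence of $\Lambda_k$-minimizers with $\Lambda_k\to\Lambda$ subconverges in $L^1_{loc}$ to a $\Lambda$-minimizer. The boundaries converge locally in the Hausdorff sense, and the area density is upper semicontinuous.
\item[(M2)] Outside a closed singular set, which is empty if $m\leq6$, the boundary is a $C^{1,\alpha}$ hypersurface with $|H|\leq\Lambda$. A point near which it is a Lipschitz graph is regular. Near a regular point of the limit, the convergence in (M1) is graphical, with uniform $C^{1,\alpha}$ bounds.
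\item[(M3)] Blowups at a singular point are non-flat minimizing cones. The translations that preserve such a cone form a subspace, its spine, of dimension at most $m-7$.
\item[(M4)] In $\RR^{m+1}$, a minimizer with nonempty boundary that contains a half-space is a half-space, \cite[Chapter 17]{Gi}. The regular part of the boundary of a minimizer is analytic and connected, \cite{BG}. Two nested minimizing cones whose boundaries contain their common vertex are equal, \cite{Si1}.
\end{enumerate}

Fix $0<T_1<T_2$ and let $\Omega=\{T_1<u<T_2\}$. All times below lie in $(T_1,T_2)$. By \cite[Lemma 1.1]{HI1}, $E_t$ minimizes $F\mapsto\Per(F)-\int_F|\nabla u|$. So the sets $E_t$ are $\Lambda$-minimizers in $\Omega$, with $\Lambda$ independent of $t$.

\begin{Lem}	\label{l:levels}
$\Sigma_t$ is the support of the perimeter measure of $E_t$. If $t$ is not a jump time, then $\Sigma_t=\{u=t\}$.
\end{Lem}

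\begin{proof}
Suppose that $u(x)=t$ and $x$ is not in the support. Then $E_t$ has full measure or zero measure near $x$. In the first case, (M1) shows that $E_s$ has full measure near $x$ for some $s<t$. This gives $u(x)\leq s$, which is false. In the second case $x\notin\Sigma_t$, since $E_t$ is open. Moreover, $t$ is then a jump time. Otherwise $E_s\to E_t$ as $s\downarrow t$, and by (M1) some $E_s$ with $s>t$ would have zero measure near $x$, although it is open and contains $x$.
\end{proof}

\subsection{The approximating flows}

The proof of \cite[Theorem 3.1]{HI1} produces numbers $\epsilon_i\downarrow0$ and smooth functions $u_i$ on a neighborhood of $\overline\Omega$ with the following properties. The $u_i$ converge uniformly to $u$, their gradients are uniformly bounded, and
\[
	U_i(x,z)=u_i(x)-\epsilon_iz
\]
is a classical solution of \eqref{e:imcf} on $\Omega\times\RR$. (The theorem applies since $u$ itself is a proper subsolution, and its uniqueness statement identifies the limit with $u$.) Thus $N^i_t=\{U_i=t\}$ is a smooth inverse mean curvature flow of $(n+1)$-dimensional hypersurfaces. After increasing $\Lambda$,
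\begin{align}	\label{e:Hbounds}
	\epsilon_i\leq H=|\nabla U_i|\leq\Lambda\, .
\end{align}
The sublevel sets of a smooth solution with $0<H\leq\Lambda$ are $\Lambda$-minimizers, by the divergence theorem for $\nn$. If $t_0$ is not a jump time, then
\begin{align}	\label{e:L1}
	\{U_i<t\}\to E_{t_0}\times\RR\qquad\text{in }L^1_{loc}\text{ as }(i,t)\to(\infty,t_0)\, .
\end{align}

\subsection{The equation for $v$}

Along a smooth inverse mean curvature flow, with $v=1/H$, the first variation formulas give
\begin{align}	\label{e:var}
	\partial_t\,d\mu=d\mu\, ,\qquad\partial_t\nn=-\nabla^Tv\, ,\qquad\partial_tH=-L\,v\, .
\end{align}
The last of these is \eqref{e:jacobi}. Let $\Box=H^2\partial_t-\Delta^T$, and let $\Tr_T$ be the trace over the tangent plane.

\begin{Lem}	\label{l:evol}
For a smooth function $F$ and a smooth vector field $X$ on the ambient space,
\begin{align}
	\Box\log H&=-P-|\nabla^T\log H|^2\, ,	\label{e:logH}\\
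	\Box F&=-\Tr_T\Hess_F+2\,H\,\partial_\nn F\, ,	\label{e:ambient}\\
	\Box|\nn-X|^2&\leq-2\,|\nabla^T(\nn-X)|^2+C\,|\nn-X|\,(1+|A|^2)\, .	\label{e:normal}
\end{align}
Here $C$ depends on bounds for $\|X\|_{C^2}$, $H$ and the ambient curvature.
\end{Lem}

\begin{proof}
The first identity follows from \eqref{e:jacobi}. The second follows from $\partial_tF=v\,\partial_\nn F$ and $\Delta^TF=\Tr_T\Hess_F-H\partial_\nn F$. The same computation shows that $\Box X$ is bounded. By the Codazzi equation, $\Delta^T\nn=\nabla^TH-|A|^2\nn+O(1)$, while $H^2\partial_t\nn=\nabla^TH$. So $\Box\nn=|A|^2\nn+O(1)$, and this gives \eqref{e:normal}.
\end{proof}

\subsection{Levels without singular points}	\label{ss:good}

Call $t_0$ {\it good} if it is not a jump time and $\Sigma=\Sigma_{t_0}$ has no singular points. Choose a smooth closed hypersurface $N$ with a collar $N\times(-1,1)\subset\Omega$ in which $\Sigma$ is the graph of a $C^{1,\alpha}$ function, with $E_{t_0}$ below it. We identify graphs with their domains by projecting along the collar.

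\begin{Lem}	\label{l:conv}
Let $t_0$ be good and let $(i,t)\to(\infty,t_0)$. On each bounded range of $z$, the hypersurfaces $N^i_t$ are graphs over $N\times\RR$ that converge to $\Sigma\times\RR$ in $C^1$. For each $q<\infty$, the curvature $A$ is bounded in $L^q$, and the functions $H$ and $P-H^2$ converge weakly in $L^q$ to those of $\Sigma\times\RR$. In particular, $H\geq0$ on $\Sigma$.
\end{Lem}

\begin{proof}
The graphical convergence, with uniform $C^{1,\alpha}$ bounds, follows from Lemma~\ref{l:levels}, \eqref{e:L1} and (M2). Since $H$ is bounded, the Calder\'on--Zygmund estimate bounds the graph functions $f$ in $W^{2,q}$. So their Hessians converge weakly in $L^q$.

In coordinates, $A$ is an affine function of the Hessian $f_{ab}$, with coefficients that depend smoothly on the point, $f$ and $Df$. These coefficients converge uniformly. This gives the weak convergence of $H$. Next,
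\[
	|A|^2-H^2=g^{ac}g^{bd}\,(A_{ab}A_{cd}-A_{ac}A_{bd})\, .
\]
The part that is quadratic in the Hessian is thus a combination of the minors
\[
	f_{ab}f_{cd}-f_{ac}f_{bd}=\partial_b(f_af_{cd})-\partial_c(f_af_{bd})\, .
\]
These converge as distributions and are bounded in $L^q$, so they converge weakly. Finally, $\Ric(\nn,\nn)$ converges uniformly.
\end{proof}

A {\it slab} is a set $N^i_t\cap\{j\leq z\leq j+1\}$ with $j$ an integer. It is a translate of $N^i_{t+\epsilon_ij}\cap\{0\leq z\leq1\}$. So there is $\delta>0$ such that, for $i$ large, the bounds of Lemma~\ref{l:conv} hold uniformly on all slabs with
\begin{align}	\label{e:range}
	|t-t_0|\leq\delta\qquad\text{and}\qquad\epsilon_i|j|\leq2\delta\, .
\end{align}
These slabs are uniformly bi-Lipschitz to $N\times[0,1]$. By H\"older's inequality with $P\in L^{n+1}$ and the $W^{1,1}$ Sobolev inequality for $\varphi^2$, on each of them
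\begin{align}	\label{e:form}
	\int|P|\,\varphi^2\leq C\,\|\varphi\|_{W^{1,2}}\,\|\varphi\|_{L^2}\, .
\end{align}

\section{The stable case}	\label{s:stable}

In this section we bound $v$ from above and prove:

\begin{Pro}	\label{p:stable}
If $t_0$ is good and the minimal part of $\Sigma_{t_0}$ is strictly stable, then $t_0$ is regular.
\end{Pro}

We assume these hypotheses throughout the section. All constants are independent of $i$ and $t$.

\subsection{The index form on nearby levels}

The first step transfers the stability from the limit to the approximating flows.

\begin{Lem}	\label{l:coercive}
There are $\sigma\in(0,1)$, $K$ and $\delta>0$ so that, for $i$ large, on every slab satisfying \eqref{e:range} and for every $\varphi\in W^{1,2}$,
\begin{align}	\label{e:coercive}
	\int P\,\varphi^2\leq(1-\sigma)\int|\nabla^T\varphi|^2-\sigma\int\varphi^2+K\int H^2\varphi^2\, .
\end{align}
\end{Lem}

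\begin{proof}
If not, then after translating in $z$ we get $(i_k,t_k)\to(\infty,t_0)$ and functions $\varphi_k$ on $N^{i_k}_{t_k}\cap\{0\leq z\leq1\}$ with $\int\varphi_k^2=1$ and
\begin{align}	\label{e:fails}
	\int P\,\varphi_k^2>\Big(1-\frac1k\Big)\int|\nabla^T\varphi_k|^2-\frac1k+k\int H^2\varphi_k^2\, .
\end{align}
By \eqref{e:form}, the $\varphi_k$ are bounded in $W^{1,2}$ and $\int H^2\varphi_k^2\to0$. A subsequence converges weakly in $W^{1,2}$ to a function $\varphi$ on $\Sigma\times[0,1]$. By Rellich's theorem, $\varphi_k^2\to\varphi^2$ strongly in $L^r$ for some $r>1$, so $\int\varphi^2=1$. Lemma~\ref{l:conv} now gives
\[
	\int H\varphi^2=\lim\int H\varphi_k^2\leq\lim\Big(\int H^2\varphi_k^2\Big)^{1/2}=0\, .
\]
Since $H\geq0$, we have $H\varphi=0$. Using the lemma again,
\[
	\lim\int P\,\varphi_k^2=\lim\int(P-H^2)\,\varphi_k^2=\int(P-H^2)\,\varphi^2=\int P\,\varphi^2\, .
\]
So \eqref{e:fails} and lower semicontinuity give $\int|\nabla^T\varphi|^2\leq\int P\varphi^2$. Dropping the derivative in $z$, we get $\int_0^1Q(\varphi(\cdot,z))\,dz\leq0$. For almost every $z$, the function $\varphi(\cdot,z)$ is in $W^{1,2}(\Sigma)$ and vanishes where $H\neq0$. It is nonzero for a set of $z$ of positive measure. This contradicts strict stability.
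\end{proof}

\subsection{The upper bound for $v$}

The next inequality holds for all powers of $v$. The constant in front of its gradient term tends to one as $p\to0$, and this is what allows us to use \eqref{e:coercive}.

\begin{Lem}	\label{l:energy}
Let $p>0$, and let $\eta=\eta(z)$ be smooth and supported in $\{\epsilon_i|z|\leq\delta\}$. Set $w=v^{1+p/2}$ and $\varphi=\eta w$. On $N^i_t$, for $|t-t_0|\leq\delta$,
\begin{align}	\label{e:energy}
	\frac1p\,\frac d{dt}\int\eta^2v^p\leq-\frac2{p+2}\int|\nabla^T\varphi|^2+\int P\,\varphi^2+2\int\eta'^2w^2+\Big(\frac1p+\frac1{p^2}\Big)\int\eta^2v^p\, .
\end{align}
\end{Lem}

\begin{proof}
By \eqref{e:jacobi} and \eqref{e:var},
\[
	\frac1p\,\frac d{dt}\int\eta^2v^p=\int\eta^2v^{p+1}\Delta^Tv+\int P\,\varphi^2+\frac1p\int\big(\eta^2v^p+2\,\eta\,v^{p+1}\partial_\nn\eta\big)\, .
\]
Integrating by parts and substituting $\eta\nabla^Tw=\nabla^T\varphi-w\nabla^T\eta$, the first term is
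\begin{multline*}
	\frac4{(p+2)^2}\int\Big(-(p+1)\,|\nabla^T\varphi|^2+p\,w\,\langle\nabla^T\eta,\nabla^T\varphi\rangle+w^2\,|\nabla^T\eta|^2\Big)\\
	\leq\frac2{p+2}\int\big(-|\nabla^T\varphi|^2+\eta'^2w^2\big)\, .
\end{multline*}
For the last term, use $\frac2p\,|\eta\,\eta'|\,v^{p+1}\leq\eta'^2w^2+p^{-2}\eta^2v^p$.
\end{proof}

\begin{Lem}	\label{l:integral}
Let $p_0=2\sigma$. For $i$ large,
\[
	\int_{t_0-\delta/2}^{t_0+\delta/2}\int_{N^i_t\cap\{|z|\leq1\}}v^{p_0+2}\,dt\leq C\, .
\]
\end{Lem}

\begin{proof}
Let $p=p_0$, so that $\frac2{p+2}\geq1-\sigma$. Fix a cutoff function $\chi$ that is one on $[-\delta/2,\delta/2]$ and is supported in $(-\delta,\delta)$. Set
\[
	\eta(z)=\frac{\chi(\epsilon_iz)}{\cosh(\lambda z)}\, ,\qquad8\lambda^2=\sigma\, .
\]
The slabs have bounded area, so $\int\eta^2\leq C$. Since $v\leq1/\epsilon_i$ by \eqref{e:Hbounds},
\[
	2\int\eta'^2w^2\leq4\lambda^2\int\varphi^2+C\,\epsilon_i^{-p}\,e^{-\lambda\delta/\epsilon_i}\leq\frac\sigma2\int\varphi^2+1
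\]
for $i$ large. Sum \eqref{e:coercive} over the slabs and insert the result in \eqref{e:energy}. Since $H^2\varphi^2=\eta^2v^p$, the function $y(t)=\int\eta^2v^p$ satisfies
\[
	\frac{y'}p\leq-\frac\sigma2\int\eta^2v^{p+2}+C\int\eta^2v^p+1\leq-\frac\sigma4\int\eta^2v^{p+2}+C\, .
\]
H\"older's inequality turns this into $y'\leq-c\,y^{1+2/p}+C$ on $[t_0-\delta,t_0+\delta]$. It follows that $y(t_0-\delta/2)\leq C$, whatever the value of $y(t_0-\delta)$. Integrating the displayed inequality from $t_0-\delta/2$ proves the lemma.
\end{proof}

\begin{Lem}	\label{l:sup}
For $i$ large, $v\leq C$ on $N^i_t\cap\{|z|\leq\frac12\}$ for $|t-t_0|\leq\delta/4$.
\end{Lem}

\begin{proof}
This is Moser iteration. By \eqref{e:energy}, \eqref{e:form} and $v\geq1/\Lambda$, for all $p\geq p_0$,
\begin{align}	\label{e:moser}
	\frac d{dt}\int\eta^2v^p+\frac{p_0}{p_0+2}\int|\nabla^T(\eta w)|^2\leq C\,(1+p)^2\int(\eta^2+\eta'^2)\,v^{p+2}\, .
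\end{align}
Let $\beta=1+\frac2{n+2}$ and $p_j=p_0\beta^j$. Let $Z_j$ be the part of the flow where $|z|\leq\frac12+2^{-j-1}$ and $|t-t_0|\leq\delta\,(\frac14+2^{-j-2})$, and set $I_j=\iint_{Z_j}v^{p_j+2}$. With cutoff functions in $z$ and $t$, \eqref{e:moser} gives, for $w=v^{1+p_j/2}$,
\[
	\sup_t\int_{Z_{j+1}}v^{p_j}+\iint_{Z_{j+1}}\big(|\nabla^Tw|^2+w^2\big)\leq C^{j+1}I_j\, .
\]
On each time slice of $Z_{j+1}$, the H\"older and Sobolev inequalities give
\[
	\int v^{p_{j+1}+2}\leq\|w\|^2_{L^{2(n+2)/n}}\Big(\int v^{p_j}\Big)^{\beta-1}\leq C\,\|w\|^2_{W^{1,2}}\Big(\int v^{p_j}\Big)^{\beta-1}\, .
\]
So $I_{j+1}\leq(C^{j+1}I_j)^\beta$, and hence $I_j^{1/\beta^j}\leq C\,I_0$. Lemma~\ref{l:integral} bounds $I_0$. Letting $j\to\infty$ proves the lemma.
\end{proof}

\subsection{Smoothness}

\begin{proof}[Proof of Proposition~\ref{p:stable}]
We now have $1/\Lambda\leq v\leq C$ on the region of Lemma~\ref{l:sup}. Write the flow there as the graph of $f_i(y,z,t)$, and let $y^a$ be local coordinates on $N\times\RR$. In these coordinates, \eqref{e:jacobi} reads
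\[
	v_t=v^2g^{ab}\,v_{ab}+b^a\,v_a+P\,v^3\, .
\]
The drift $b^a$ is bounded. Indeed, it consists of $v^2\Delta^Ty^a$ and $v\,\partial_\nn y^a$, and $\Delta^Ty^a$ is bounded since $H$ is. The last term is bounded in every $L^q$. So the Krylov--Safonov estimate, \cite[Chapter VII]{Li}, gives a uniform interior H\"older bound for $v$, and so for $H$, in space and time.

The elliptic Schauder estimate then bounds $f_i(\cdot,t)$ in $C^{2,\alpha}$. The derivative $\partial_tf_i$ is $v$ times a smooth positive function of the point, $f_i$ and $Df_i$, so it lies between positive constants. By interpolation, $\partial_tf_i$ and $D^2f_i$ are uniformly H\"older in space and time. The flow equation for $f_i$ is uniformly parabolic along $f_i$, since $H$ lies between positive constants. Differentiating it and using the parabolic Schauder estimates bounds all derivatives of $f_i$ on a smaller region.

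A subsequence of the $f_i(y,0,t)$ therefore converges, for $t$ near $t_0$, to a smooth function $f(y,t)$ with $f_t>0$. Since $u_i\to u$ uniformly, $u(y,f(y,t))=t$. By the inverse function theorem, $u$ is smooth, with $\nabla u\neq0$, near $\Sigma=\{u=t_0\}$.
\end{proof}

\section{The remaining good times}	\label{s:unstable}

When the minimal part is not strictly stable, we bound $v$ from below. The tool is Geroch's computation, localized as in the proof by Fischer-Colbrie and Schoen, \cite{FS}, that a positive Jacobi field implies stability.

\begin{Pro}	\label{p:unstable}
If $t_0$ is good and the minimal part of $\Sigma=\Sigma_{t_0}$ is not strictly stable, then
\[
	\lim_{r\downarrow0}\ r^{-1/2}\,\Vol\{t_0\leq u\leq t_0+r\}=\infty\, .
\]
\end{Pro}

\begin{proof}
Choose $\psi\in W^{1,2}(\Sigma)$ with $\int\psi^2=1$, $H\psi=0$ and $Q(\psi)\leq0$. Extend it to the collar so that it is constant along the lines $\{y\}\times(-1,1)$. Given $\sigma>0$, choose $\xi\in C^\infty_c(\RR)$ with $\int\xi^2=1$ and $\int\xi'^2\leq\sigma$. Set
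\[
	\Psi=\psi\,\xi(z)\, ,\qquad G_i(t)=\int_{N^i_t}H^2\,\Psi^2\, .
\]

{\it The evolution of $G_i$.} If $\psi$ is smooth, then \eqref{e:var} gives
\[
	G_i'=-2\int\Psi^2\,\frac{L\,v}v+G_i+2\int H\,\Psi\,\partial_\nn\Psi\, .
\]
Integrating by parts,
\[
	-\int\Psi^2\,\frac{\Delta^Tv}v=\int\Big(2\,\Psi\,\langle\nabla^T\Psi,\nabla^T\log v\rangle-\Psi^2\,|\nabla^T\log v|^2\Big)\leq\int|\nabla^T\Psi|^2\, .
\]
Since the $N^i_t$ are graphs with bounded slope, we get
\begin{align}	\label{e:geroch}
	G_i'\leq2\int\big(|\nabla^T\Psi|^2-P\,\Psi^2\big)+G_i+C\,\|\Psi\|_{W^{1,2}}\,G_i^{1/2}\, .
\end{align}
For fixed $i$ the flow is smooth, so this extends by approximation to $\psi\in W^{1,2}$.

Now let $(i,t)\to(\infty,t_0)$. The function $\Psi^2$ is in $L^r$ for some $r>1$, and $H\Psi=0$ on $\Sigma\times\RR$. So Lemma~\ref{l:conv} gives
\[
	G_i(t)\leq\Lambda\int H\,\Psi^2\to0\, ,\qquad\int P\,\Psi^2=\int(P-H^2)\,\Psi^2+G_i(t)\to\int_{\Sigma}P\,\psi^2\, .
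\]
Hence the right side of \eqref{e:geroch} tends to $2Q(\psi)+2\int\xi'^2\leq2\sigma$. So there is $r_\sigma>0$ such that, for $r\leq r_\sigma$ and $i$ large,
\begin{align}	\label{e:slow}
	G_i\leq G_i(t_0)+3\,\sigma\,r\quad\text{on }[t_0,t_0+r]\, ,\qquad\text{and}\qquad G_i(t_0)\to0\, .
\end{align}

{\it The volume.} By H\"older's inequality, on $N^i_t$,
\[
	\int|\psi|^{2/3}\,\xi^2\leq G_i^{1/3}\,\Big(\int v\,\xi^2\Big)^{2/3}\, .
\]
After decreasing $r_\sigma$, the left side is at least $\frac12\int_\Sigma|\psi|^{2/3}$. Thus $\int v\,\xi^2\geq c\,G_i^{-1/2}$, where $c>0$ depends on $\psi$ but not on $\sigma$. By the coarea formula and \eqref{e:slow},
\[
	\int_{\{t_0\leq U_i\leq t_0+r\}}\xi^2=\int_{t_0}^{t_0+r}\int_{N^i_t}v\,\xi^2\,dt\geq\frac{c\,r}{\big(G_i(t_0)+3\sigma r\big)^{1/2}}\, .
\]
As $i\to\infty$, the upper limit of the left side is at most $\Vol\{t_0\leq u\leq t_0+r\}$. So this volume is at least $c\,(r/3\sigma)^{1/2}$ for $r\leq r_\sigma$. Since $\sigma$ is arbitrary, the proposition follows.
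\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
At a regular time, $\{u=t\}$ is a smooth hypersurface with $H>0$, so none of (a)--(c) holds. The converse is Proposition~\ref{p:stable}, and the volume growth is Proposition~\ref{p:unstable}.

Let $\mathcal T$ be the set of times in $(T_1,T_2)$ where (c) holds, and let $K>0$. Each $t\in\mathcal T$ is the center of arbitrarily short intervals $I\subset(T_1,T_2)$ with $|I|^{1/2}\leq\Vol\{u\in I\}/K$. By the Vitali covering lemma, $\cH^{1/2}(\mathcal T)\leq C\,\Vol(\Omega)/K$. Now let $K\to\infty$.
\end{proof}

\section{The singular points}	\label{s:points}

We next show that $H$ decays superlinearly at the singular points. The estimate is proven for smooth solutions and is then applied to the $U_i$. This section is not needed when $\dim M\leq7$.

\subsection{The local scale}

Let $B$ be the unit ball in $\RR^{m+1}$, with a smooth metric $g$ on $\overline B$ that lies between $\frac12$ and $2$ times the Euclidean metric. Let $U$ be a smooth solution of \eqref{e:imcf} on $\overline B$ with $0<H\leq\Lambda$. Let $d(x)=1-|x|$. The {\it local scale} $\ell(x)$ is the largest $r\leq d(x)$ such that the Euclidean unit normals of the level sets, at any two points of the Euclidean ball $B_r(x)$, differ by at most $\frac1{10}$.

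The function $\ell$ is positive and $1$-Lipschitz, and it equals $d$ near $\partial B$. In $B_{\ell(x)}(x)$, all the level sets are graphs over one hyperplane, with slope at most one.

\begin{Pro}	\label{p:decay}
There is $\gamma=\gamma(m)>1$ such that $H\leq C\,(\ell/d)^\gamma$ on $B$, where $C$ depends only on $g$ and $\Lambda$.
\end{Pro}

\subsection{Blowups}	\label{ss:blowup}

Suppose that Proposition~\ref{p:decay} is false. Let $\gamma_k=1+1/k$. For each $k$ there are $g$ and $\Lambda$ for which the maximum of $H\,(d/\ell)^{\gamma_k}$ can be made as large as we like by the choice of $U$. Since $H\leq\Lambda$ and $d\leq1$, both $\ell/d$ and $\ell$ are then as small as we like at the maximum point. Translate this point to $0$ and rescale so that $\ell(0)=1$. Equation \eqref{e:imcf} is invariant under rescaling.

This gives a sequence of solutions $W_k$ on domains that exhaust $\RR^{m+1}$, with $\sup H\to0$ and $d(0)\to\infty$. We may assume that the metrics converge smoothly to a constant metric, which we use on the limit. We may also assume that the local scales converge locally uniformly to a Lipschitz function $\ell_\infty$, with $\ell_\infty(0)=1$. Let $h_k=H/H(0)$ for $W_k$, and define the upper relaxed limit
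\[
	h(x)=\sup\big\{\limsup h_k(x_k)\ :\ x_k\to x\big\}\, .
\]
It is upper semicontinuous. By the choice of the base points, $h_k\leq(\ell\,d(0)/d)^{\gamma_k}$, so
\begin{align}	\label{e:h}
	0\leq h\leq\ell_\infty\, ,\qquad h(0)=1\, .
\end{align}

By (M1), whenever $y_k\to y$, the sets $\{W_k<W_k(y_k)\}$ subconverge to a minimizer whose boundary contains $y$. We call this boundary a {\it leaf}. Before defining $h$, we pass to a subsequence so that the sets for $y_k=0$ converge to a minimizer $E$, with leaf $\Sigma$. Every other limit set contains $E$ or is contained in $E$.

Near a point $x$ with $\ell_\infty(x)>0$, the leaves are minimal graphs with bounded slope over discs of radius $c\,\ell_\infty(x)$. So they are smooth there, with scale-invariant bounds for all derivatives, and the convergence to them is in $C^1$. In particular,
\begin{align}	\label{e:Abound}
	|A|\leq C/\ell_\infty\qquad\text{on }\Sigma^\circ=\Sigma\cap\{\ell_\infty>0\}\, .
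\end{align}

\begin{Lem}	\label{l:nonflat}
$\Sigma$ is not a hyperplane.
\end{Lem}

\begin{proof}
If it were, then by (M4) every limit set would be a translate of the half-space $E$. By (M2), the normals of the level sets of $W_k$ would converge to a constant, uniformly on compact sets. This contradicts $\ell(0)=1$.
\end{proof}

\subsection{The limit of $v$}

The function $1/h$, with values in $(0,\infty]$, is the limit of the normalized functions $v$. We show next that it is a viscosity supersolution of the Jacobi equation on $\Sigma^\circ$; see \cite{CIL} for this notion and for relaxed limits. The curvatures are not known to converge pointwise. To get around this, we add a term involving the normal to the test function, in the spirit of the perturbed test functions of Evans, \cite{E}.

\begin{Lem}	\label{l:super}
Let $\phi>0$ be smooth near $x_0\in\Sigma^\circ$. If the restriction of $h\phi$ to $\Sigma$ has a positive local maximum at $x_0$, then $L\phi(x_0)\leq0$, where $L$ is the stability operator of $\Sigma$.
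\end{Lem}

\begin{proof}
Multiplying $\phi$ by $1-|x-x_0|^4$, we may assume that the maximum is strict. Extend $\phi$ smoothly to a small closed ball $D$ about $x_0$, where $x_0$ is the only maximum point on $\Sigma\cap D$. Let $s$ be the signed distance to $\Sigma$, positive outside $E$, and let $X$ be its gradient.

{\it Step 1: the nearby leaves.} If $y_k\to y\in D$, then
\begin{align}	\label{e:harnack}
	\limsup|\nn(y_k)-X(y)|\leq C\,|s(y)|\, .
\end{align}
Indeed, the limit leaf through $y$ and $\Sigma$ are minimal graphs over a fixed disc, and one lies above the other. Their difference has a sign and solves a linear uniformly elliptic equation with smooth coefficients. By the Harnack inequality and the gradient estimate, its gradient at the projection of $y$ is at most $C|s(y)|$.

{\it Step 2: the test function.} Fix $K>0$. For $R$ large, let $y_k$ be a maximum point on $D$ of
\[
	\Theta=\log h_k+\log\phi+K\,|\nn-X|^2-R\,s^2\, .
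\]
Pass to a subsequence along which $h_k(x_k)\to h(x_0)$ for some $x_k\to x_0$, and $y_k\to y_R$. Comparing the values of $\Theta$ at $x_k$ and $y_k$, and using \eqref{e:harnack},
\[
	\log(h\phi)(x_0)\leq\log(h\phi)(y_R)-(R-CK)\,s(y_R)^2\, .
\]
Since $h$ is bounded on $D$ and upper semicontinuous, this forces
\begin{align}	\label{e:penalty}
	y_R\to x_0\qquad\text{and}\qquad R\,s(y_R)^2\to0\qquad\text{as }R\to\infty\, .
\end{align}
So $y_k$ is an interior maximum for $R$ and $k$ large. There $\nabla\Theta=0$, and hence $\Box\Theta\geq0$.

{\it Step 3: the inequality at $y_k$.} Write $o(1)$ for quantities that tend to zero as first $k\to\infty$ and then $R\to\infty$. Let $e=|\nabla^T(\nn-X)|$ at $y_k$, and let $a$ be the value of $|A|$ for $\Sigma$ at $x_0$. By \eqref{e:harnack} and \eqref{e:penalty}, $|\nn-X|=o(1)$. So $|\nabla^TX|=a+o(1)$ and
\begin{align}	\label{e:Ae}
	\big|\,|A|-a\,\big|\leq e+o(1)\, .
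\end{align}

Since $\Sigma$ is minimal, the ambient Laplacian of $s$ is $O(|s|)$. Together with $\Hess_s(X,\cdot)=0$ and \eqref{e:harnack}, this shows that, as $k\to\infty$, both $|\nabla^Ts|$ and $|\Tr_T\Hess_s|$ are at most $C|s(y_R)|$. As $H\to0$, \eqref{e:ambient} and \eqref{e:penalty} give
\[
	\nabla^T(R\,s^2)=o(1)\, ,\qquad\Box(R\,s^2)=o(1)\, ,\qquad\Box\log\phi=-\Delta_\Sigma\log\phi(x_0)+o(1)\, .
\]
By \eqref{e:normal} and \eqref{e:Ae},
\[
	\Box|\nn-X|^2\leq-2\,e^2+o(1)\,(1+e^2)\, .
\]
Since $\nabla^T\Theta=0$, we have $\nabla^T\log H=-\nabla^T\log\phi+o(1)\,(1+e)$. The ambient curvature tends to zero, so \eqref{e:logH} gives
\[
	\Box\log H\leq-|A|^2-|\nabla_\Sigma\log\phi|^2(x_0)+o(1)\,(1+e^2)\, .
\]
Add these up and use $\Box\Theta\geq0$. Absorbing $o(1)\,e^2$ and using \eqref{e:Ae},
\[
	\frac{\Delta_\Sigma\phi}\phi(x_0)\leq-|A|^2-K\,e^2+o(1)\leq-\frac K{K+1}\,a^2+o(1)\, .
\]
Letting $K\to\infty$ gives $L\phi(x_0)\leq0$.
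\end{proof}

\subsection{Comparison with the curvature}

By \eqref{e:h} and \eqref{e:Abound}, the supersolution $1/h$ is at least a multiple of $|A|$. We now show that this is impossible unless it is infinite.

\begin{proof}[Proof of Proposition~\ref{p:decay}]
In the setting of Section~\ref{ss:blowup}, let $\kappa=\sup_{\Sigma^\circ}|A|\,h<\infty$.

Suppose first that $\kappa=0$. By Lemma~\ref{l:nonflat} and (M4), $A\neq0$ almost everywhere on $\Sigma^\circ$, so $1/h=\infty$ almost everywhere. By Lemma~\ref{l:super}, $1/h$ is superharmonic on $\Sigma^\circ$. For every $j$, the superharmonic function $\min\{1/h,j\}$ equals $j$ almost everywhere, and so everywhere. This contradicts $h(0)=1$.

Thus $\kappa>0$. Choose $x_j\in\Sigma^\circ$ with $|A|\,h(x_j)\to\kappa$. Translate $x_j$ to $0$, and divide both lengths and $h$ by $\ell_\infty(x_j)$. This preserves $|A|\,h$. In a ball of fixed size, the rescaled hypersurfaces subconverge smoothly to a minimal graph $\Sigma'$. The rescaled functions are uniformly bounded there by \eqref{e:h}. Let $h'$ be their upper relaxed limit. Then $|A|\,h'\leq\kappa$ on $\Sigma'$, with equality at $0$. By the stability of viscosity supersolutions, \cite[Section 6]{CIL}, $1/h'$ is a supersolution of the Jacobi equation on $\Sigma'$.

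Near $0$, the function $|A|$ is smooth and positive. Simons' identity and the refined Kato inequality, \cite{SSY}, give
\begin{align}	\label{e:simons}
	|A|\,L|A|\geq\frac2m\,\big|\nabla^T|A|\big|^2\, .
\end{align}
So $1/h'-|A|/\kappa$ is a nonnegative supersolution that vanishes at $0$. By the strong maximum principle it vanishes near $0$, and so $L|A|\leq0$ there. Then \eqref{e:simons} shows that $|A|$ is constant near $0$. But this gives $L|A|=|A|^3>0$, a contradiction.
\end{proof}

\subsection{The singular times}

We also need the following bound for the singular points of all the levels together. Its proof is in Appendix~\ref{a:dim}.

\begin{Lem}	\label{l:dim}
For $n\geq7$, the set $\Sing$ has Hausdorff dimension at most $n-7$.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
Take $\Omega\supset K$. Cover $K\times\{0\}$ by the half-size balls of finitely many coordinate balls in $\Omega\times\RR$, each of which satisfies the hypotheses of Proposition~\ref{p:decay} after rescaling. Let $\gamma=\gamma(n+1)$, and let $\ell_i$ be the local scale of $U_i$ in one of these balls.

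Suppose that $x_0$ is a singular point of $\Sigma_t$ and that $(x_0,0)$ lies in the half-size ball. The set $E_t$ is a limit of sets $E_s$ where $s<t$ is not a jump time. So, by \eqref{e:L1}, there are $t_i$ with $\{U_i<t_i\}\to E_t\times\RR$. It follows that $\ell_i(x_0,0)\to0$. Otherwise $\Sigma_t\times\RR$ would be a Lipschitz graph near $(x_0,0)$, and $x_0$ would be regular by (M2). Since $\ell_i$ is Lipschitz, Proposition~\ref{p:decay} gives, on a ball of fixed size about $x_0$,
\[
	|\nabla u_i|\leq H\leq C\,\big(\dist(\cdot,x_0)+o(1)\big)^\gamma\, .
\]
Letting $i\to\infty$ proves the bound for $|\nabla u|$. In particular, for $r\leq r_0$, the set $u(B_r(x_0))$ lies in an interval of length $C\,r^{1+\gamma}$.

Let $b>n-7$. By Lemma~\ref{l:dim}, we can cover $\Sing\cap K$ by balls $B_{r_j}(x_j)$ centered in this set, with $\sum r_j^b$ as small as we like. Their images under $u$ lie in intervals $I_j$ of length $C\,r_j^{1+\gamma}$. Hence $u(\Sing\cap K)$ has $\cH^{b/(1+\gamma)}$ measure zero. This gives the bound for the dimension of $u(\Sing)$. If $n-8-\gamma<0$, then this dimension is less than one, so almost every level has no singular points. Otherwise $b-1-\gamma>0$, and
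\[
	\int\ \sum_{\{j\,:\,t\in I_j\}}r_j^{\,b-1-\gamma}\,dt\leq C\sum_jr_j^b\, .
\]
By Fatou's lemma, $\cH^{b-1-\gamma}(\Sing\cap K\cap\Sigma_t)=0$ for almost every $t$. Let $b\downarrow n-7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:three}, $\cS$ is the union of a countable set, a set of $\cH^{1/2}$ measure zero, and $u(\Sing)$. The last set is empty if $n\leq6$. By Theorem~\ref{t:decay}, its dimension is at most $1/(1+\gamma)<\frac12$ if $n\leq8$, and at most $2/(1+\gamma)<1$ if $n=9$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dense}]
The function $u$ is smooth on the open set where its value is a regular time. Since $\cS$ has measure zero, the coarea formula gives $\nabla u=0$ almost everywhere on $\{u\in\cS\}$. On any ball in $\{u>0\}$, either $u$ is constant or it takes an interval of values, which then contains a regular time. So the open set where $u$ is smooth is dense.
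\end{proof}

\appendix

\section{The dimension of the singular set}	\label{a:dim}

Here we prove Lemma~\ref{l:dim}. For families of minimizers the result is in \cite{CMS1,CMS2}, and the covering argument is that of \cite{W} and \cite{FRS}. We check that their reasoning applies to the levels of $u$.

\begin{Lem}	\label{l:spine}
Let $\mathcal C\subset\RR^{n+1}$ be a non-flat minimizing cone with vertex $0$. Let $F$ be a minimizer that contains $\mathcal C$ or is contained in $\mathcal C$. If the density of $\partial F$ at a point $y$ is at least the density of $\partial\mathcal C$ at $0$, then $y$ is in the spine of $\mathcal C$.
\end{Lem}

\begin{proof}
Any blowdown of $F$ is a minimizing cone that is nested with $\mathcal C$, so it equals $\mathcal C$ by (M4). Thus the density of $\partial F$ at infinity is at most its density at $y$. By the monotonicity formula, $F$ is a cone with vertex $y$, and so $F=\mathcal C+y$.

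By scaling, $\mathcal C+\lambda y$ lies on the same side of $\mathcal C$ for all $\lambda>0$. So, after replacing $y$ by $-y$ if necessary, $\langle\nn,y\rangle\geq0$ on the regular part of $\partial\mathcal C$. This function is a bounded Jacobi field that is homogeneous of degree zero. Hence it is superharmonic on the regular part of the link. The singular set of the link has zero capacity, so the function is locally constant, and $|A|^2\langle\nn,y\rangle=0$. By (M4), $A\neq0$ almost everywhere. So $\langle\nn,y\rangle=0$, and $\mathcal C$ is invariant under translation by $y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dim}]
We work in a fixed chart. For $x\in\Sing$, let $\theta(x)$ be the density of $\Sigma_{u(x)}$ at $x$. Fix a small $\epsilon>0$. We claim that for each $x\in\Sing$ there is an integer $k$ with the following property: for every $r<1/k$, the points $x'\in\Sing\cap B_r(x)$ with $|\theta(x')-\theta(x)|\leq1/k$ lie within $\epsilon r$ of an $(n-7)$-plane through $x$.

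If not, then the property fails along a sequence $r_k\to0$. We may assume that the blowups of $E_{u(x)}$ at $x$ by $1/r_k$ converge to a cone $\mathcal C$. By (M3), its spine lies in an $(n-7)$-plane. So there are $x_k\in\Sing\cap B_{r_k}(x)$ with $\theta(x_k)\to\theta(x)$ whose rescalings subconverge to a point $y$ outside the spine. The rescalings of the sets $E_{u(x_k)}$ subconverge to a minimizer $F$ that is nested with $\mathcal C$. By (M1), the density of $\partial F$ at $y$ is at least $\theta(x)$. This contradicts Lemma~\ref{l:spine}, and proves the claim.

Sort the points of $\Sing$ by $k$, and by which interval $[j/k,(j+1)/k)$ contains $\theta$. This writes $\Sing$ as a countable union of sets $S$ such that, for $x\in S$ and $r<1/k$, the set $S\cap B_r(x)$ can be covered by $C\,\epsilon^{7-n}$ balls of radius $4\epsilon r$ centered in $S$. Here $C$ depends only on $n$. Iterating this covering gives
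\[
	\dim S\leq\frac{\log(C\,\epsilon^{7-n})}{\log(1/4\epsilon)}\, .
\]
The right side tends to $n-7$ as $\epsilon\to0$.
\end{proof}

\end{document}
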